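\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Ti}{T_{\mathrm{iso}}}
\newcommand{\mi}{\mu_{\mathrm{iso}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}

\title{On finite-time isotropisation, condensation and relaxation to equilibrium in the Landau equation for bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}

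\begin{document}
\maketitle

\begin{abstract}
We study the spatially homogeneous Landau equation for bosons in three dimensions, with hard potentials or Maxwell molecules. For every integrable datum of finite energy, with no symmetry or smallness assumption, we construct a global measure-valued solution which conserves mass, momentum and energy. Every such solution converges to the Bose--Einstein equilibrium, and below the critical temperature it forms a Dirac mass in finite time. The construction rests on a rigidity property of the collisions: the gas cannot condense without first reaching an exactly isotropic state, and below the critical temperature it reaches such a state in finite time. We also identify the equation that holds after condensation. The condensate acts on the remaining gas through a Fokker--Planck operator of Kaniadakis--Quarati type, with a temperature fixed by the conservation of energy.
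\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction}

In~\cite{Dan}, Danielewicz derived a Landau equation for quantum particles undergoing grazing collisions. For a spatially homogeneous gas of bosons with velocity density $f(t,v)\ge0$, $v\in\R^3$, it reads
\begin{equation}\label{eq:L}
 \partial_tf=\nabla\cdot\int_{\R^3}a(v-w)\big[h(f(w))\nabla f(v)-h(f(v))\nabla f(w)\big]\,\dd w,
\end{equation}
where
\[
 h(f)=f(1+f),\qquad a(z)=|z|^{\gamma}\big(|z|^2I-z\otimes z\big).
\]
Throughout, $0\le\gamma\le1$, which covers Maxwell molecules and hard potentials. The equation formally conserves the mass $m=\int f$, the momentum $\int vf$ and the energy $E=\int|v|^2f$. By translation invariance we take the momentum to be zero. The entropy
\[
 S(f)=\int\Phi(f)\,\dd v,\qquad \Phi(f)=(1+f)\log(1+f)-f\log f,
\]
increases at the rate
\begin{equation}\label{eq:D0}
 D(f)=\frac12\iint|z|^\gamma h(f)h(f_*)\,\big|z\times\big(\nabla_v\Phi'(f)-\nabla_w\Phi'(f_*)\big)\big|^2\,\dd v\,\dd w,
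\end{equation}
where $z=v-w$ and $f_*=f(w)$. Since $\Phi$ is sublinear, the entropy of a measure is defined as that of its absolutely continuous part, and maximisers may be singular.

\begin{theorem}[See~\cite{EMV,Lu04}]\label{thm:max}
Let $m,E>0$. For $\alpha\ge0$ let
\[
 F_\alpha(v)=\big(e^{|v|^2/(2\theta_\alpha)+\alpha}-1\big)^{-1},\qquad m_\alpha=\int F_\alpha,
\]
where $\theta_\alpha>0$ is fixed by $\int|v|^2F_\alpha=E$, and put $m_c=\int F_0$. Among measures with mass $m$, momentum $0$ and energy $E$, the entropy has the unique maximiser
\[
 \mu_\infty=\begin{cases}F_\alpha\ \text{ with }m_\alpha=m&\text{if }m\le m_c,\\ F_0+(m-m_c)\delta_0&\text{if }m>m_c.\end{cases}
\]
\end{theorem}

The critical mass $m_c$ is a constant multiple of $E^{3/5}$, and $m>m_c$ means that the gas is below its critical temperature. The basic dynamical question is whether the evolution produces this Dirac mass, the condensate, and whether it does so in finite time.

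Within Fokker--Planck theory this question has mainly been studied for the model of Kaniadakis and Quarati~\cite{KQ},
\begin{equation}\label{eq:KQ}
 \partial_tf=\nabla\cdot\big(\nabla f+vh(f)\big),
\end{equation}
in which the collision partners are replaced by a fixed heat bath. Toscani~\cite{Tos} proved that large solutions of~\eqref{eq:KQ} blow up. Carrillo, Hopf and Rodrigo~\cite{CHR}, whose paper is the starting point of this one, treated a one-dimensional analogue. They continued its solutions past blow-up as measures and proved condensation in finite time and relaxation to equilibrium. Hopf~\cite{Hopf} obtained the corresponding results for isotropic solutions of~\eqref{eq:KQ} in three dimensions, together with partial results for anisotropic ones. The last two works depend on comparison principles.

Equation~\eqref{eq:L} has no comparison principle, and no point in velocity space is singled out by its coefficients. Moreover, its diffusion matrix $a*h(f)$ involves $\int f^2$, which is infinite already for $f=F_0$. The linearised equation was analysed by Lemou~\cite{Lem}, and the passage from the quantum Boltzmann operator to the quantum Landau operator is studied in~\cite{GPTW}. The bibliography of~\cite{GPTW} also lists a work on global solutions above the critical temperature, which we have not seen. Below the critical temperature we know of formal and numerical studies of isotropic solutions~\cite{Cha,LPT}, but of no published global theory, even in the isotropic case. Here we develop such a theory for arbitrary data.

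\paragraph{Strategy of the proof and summary of the results.}
A particle of velocity $w$ makes the other particles diffuse along the spheres centred at $w$, with strength $h(f(w))$. If mass concentrates at a point, then $\int h(f)$ diverges, and the diffusion along the spheres about that point becomes infinitely fast. The entropy production quantifies this. It controls
\[
 \int h(f(w))\,Q(w)\,\dd w,\qquad Q(w)=\int|v-w|^\gamma\frac{|(v-w)\times\nabla f|^2}{h(f)}\,\dd v,
\]
and $Q(w)$ vanishes only if $f$ is radial about $w$.

As in~\cite{Hopf}, we approximate the problem by truncating the mobility $h$ (Section~\ref{sec:approx}). In Section~\ref{sec:aniso} we pass to the limit with a new clock $s$, given by $\dd s=\big(\int\jb w^{2+\gamma}h(f)\big)\dd t$, in the spirit of the parametrised solutions of~\cite{EM}. No singular part appears at finite $s$. If $s=\infty$ corresponds to a finite physical time $\Ti$, we show that the solution converges to a radial measure as $s\to\infty$, with no loss of energy. In Section~\ref{sec:iso} we continue the solution from this measure and identify the contribution of the condensate. Section~\ref{sec:long} treats the long-time behaviour. There one has to exclude the stationary states in which a condensate coexists with a bounded density. In place of the comparison arguments of~\cite{CHR,Hopf} we use a maximum principle over the levels of $f$ (Lemma~\ref{l:level}), which needs no symmetry.

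For every non-zero $f_0\ge0$ of finite mass and energy we obtain the following.
\begin{enumerate}[a)]
\item \textbf{Global existence} of a measure-valued solution which conserves mass, momentum and energy and satisfies the entropy inequality (Theorem~\ref{thm:ex}).
\item \textbf{Isotropisation in finite time.} No condensate forms before the solution has reached an exactly radial state (Propositions~\ref{p:limit} and~\ref{p:iso}). If $m>m_c$, it reaches such a state in finite time (Theorem~\ref{thm:long}).
\item \textbf{An equation for the condensed gas.} The condensate enters through a weighted version of the operator in~\eqref{eq:KQ}, see~\eqref{eq:cond} and Proposition~\ref{p:radial}.
\item \textbf{Condensation in finite time} whenever $m>m_c$, and \textbf{relaxation to $\mu_\infty$} for every mass (Theorem~\ref{thm:long}).
\end{enumerate}
Uniqueness is not proved, and soft potentials, including the Coulomb case, are not covered. At times when the density is unbounded, solutions may undergo instantaneous angular rearrangements. These are described by an equation, but we do not decide whether they occur.

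\paragraph{Conventions.}
We write $\jb v=(1+|v|^2)^{1/2}$ and $b(f)=f/(1+f)=e^{-\Phi'(f)}$. Measures are non-negative, absolutely continuous measures are identified with their densities, and weak convergence of finite measures is tested against bounded continuous functions. We fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The parameter $\ve\le1/2$ runs through a sequence tending to $0$, and subsequences are not relabelled. Constants $c,C>0$ do not depend on $\ve$ or on time unless this is indicated.

\paragraph{Other models.}
For isotropic solutions of the Boltzmann--Nordheim equation there is an extensive theory of measure solutions, condensation and relaxation~\cite{Lu04,Lu13,EV14,EV15,CL,LuoLiu}. Without isotropy, local well-posedness is proved in~\cite{BE}, and global existence for a class of data of high temperature in~\cite{LiLu}. Non-radial condensation for three-wave kinetic equations is studied in~\cite{ST}. For the classical Landau equation and the Landau equation for fermions, where no concentration occurs, hard potentials are treated in~\cite{DV} and~\cite{Bag}.

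\section{Measure-valued solutions and their approximation}\label{sec:approx}

\subsection{The notion of solution and the main theorems}

For $w\in\R^3$ let
\[
 \Lambda_w\vp(v)=\nabla\cdot\big(a(v-w)\nabla\vp(v)\big).
\]
In polar coordinates about $w$, this is $|v-w|^\gamma$ times the Laplace--Beltrami operator of the unit sphere. For a measure $\mu$ of finite mass and energy define the convex function $V[\mu]$, up to a constant, and the function $G[\mu,\vp]$ by
\[
 \nabla V[\mu](v)=2\int|v-w|^\gamma(v-w)\,\mu(\dd w),\qquad
 G[\mu,\vp](w)=\int\Lambda_w\vp\,\dd\mu-\nabla V[\mu](w)\cdot\nabla\vp(w).
\]
Since $\nabla\cdot a=-2|z|^\gamma z$, equation~\eqref{eq:L} and its weak form are
\begin{equation}\label{eq:weak}
 \partial_tf=\mathcal Q(f):=\nabla\cdot\big((a*h(f))\nabla f+h(f)\nabla V[f]\big),\qquad
 \frac{\dd}{\dd t}\int\vp f=\int G[f,\vp]\,h(f)\,\dd w.
\end{equation}
We have $G[\mu,\vp]=0$ for $\vp=1,v_i,|v|^2$, and $|G[\mu,\vp](w)|\le C_\vp\jb w^{2+\gamma}$ for $\vp\in C_c^\infty$.

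If $\vp$ is radial, with $\nabla\vp=\psi(|v|)v$, then
\begin{equation}\label{eq:rad}
 \Lambda_w\vp(v)=|v-w|^\gamma\Big(2\psi\,w\cdot(w-v)+\frac{\psi'}{|v|}|v\times w|^2\Big).
\end{equation}
Put $\bar\Lambda_w=\frac12(\Lambda_w+\Lambda_{-w})$. The inequality $1-x^\gamma\le1-x^2$ on $[0,1]$ gives
\[
 0\le\big(|v+w|^\gamma-|v-w|^\gamma\big)\,v\cdot w\le4|w|^2(|v|+|w|)^\gamma .
\]
Hence, for radial $\vp$,
\begin{align}
 |\bar\Lambda_w\vp(v)|&\le C|\nabla^2\vp(v)|\,\jb v^\gamma|w|^2\jb w^\gamma,\label{eq:radup}\\
 \bar\Lambda_w\vp(v)&\ge\psi(|v|)\,|w|^2\max\{|v|,|w|\}^\gamma\qquad\text{if }\psi,\psi'\ge0.\label{eq:radlow}
\end{align}
If $\mu$ is radial too, $\Lambda_w$ may be replaced by $\bar\Lambda_w$ in $G$, so that $|G[\mu,\vp](w)|\le C\|\nabla^2\vp\|_\infty|w|^2\jb w^\gamma$. For radial $f$ the weak form therefore makes sense as soon as $\int|w|^2\jb w^\gamma h(f)<\infty$. This includes $f=F_0$.

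With $\cR=z\times(\nabla_v-\nabla_w)$, formula~\eqref{eq:D0} becomes
\[
 D(f)=2\iint|z|^\gamma(1+f)^2(1+f_*)^2\,\big|\cR\sqrt{b(f)b(f_*)}\big|^2\,\dd v\,\dd w.
\]
We use this as the definition of $D$, the derivative being taken in the sense of distributions on $\{v\ne w\}$. We also put
\[
 \cI(f)=\int|\nabla b(f)|^2+\inf_{\xi\in\R^3}\int|v-\xi|^2\jb v^\gamma h(f)\,\dd v .
\]
For radial $f$ the infimum is attained at $\xi=0$.

\begin{definition}[Solution]\label{def:sol}
Let $f_0\in L^1(\R^3)$ be non-negative, with mass $m>0$, momentum $0$ and energy $E<\infty$. Let $\mu(t)$, $t\ge0$, be measures with the same mass, momentum and energy. Write $f(t)$ for the density of the absolutely continuous part of $\mu(t)$, and $n(t)=\mu(t)(\{0\})$. We call $\mu$ a \emph{solution} with datum $f_0$ if the following holds for some $\Ti\in[0,\infty]$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} \emph{Anisotropic phase.} There are a non-decreasing Lipschitz function $\tau$ on $[0,\infty)$ with $\tau(0)=0$ and $\tau(\infty)=\Ti$, a function $\kappa\ge0$, and a weakly continuous curve of densities $g(s)\in L^1$, $s\ge0$, with $g(0)=f_0$ and with constant mass, momentum and energy, such that for a.e.\ $s$
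\begin{equation}\label{eq:H}
 H_s:=\tau'(s)h(g(s))+\kappa(s)\delta_{\bar v(s)}\quad\text{satisfies}\quad\int\jb w^{2+\gamma}\dd H_s=1 .
\end{equation}
Here $\bar v(s)$ is the minimum point of $V[g(s)]$. For all $\vp\in C_c^\infty(\R^3)$, in the sense of distributions,
\begin{equation}\label{eq:geq}
 \frac{\dd}{\dd s}\int\vp\,g(s)=\int G[g(s),\vp]\,\dd H_s .
\end{equation}
For $t<\Ti$ one has $\mu(t)=g(\min\tau^{-1}(t))$.

\item\label{S2} \emph{Isotropic phase.} If $\Ti<\infty$, then $g(s)\to\mu(\Ti)$ weakly as $s\to\infty$. On $[\Ti,\infty)$ the curve $\mu$ is radial and weakly continuous, and $\mu(t)=f(t)+n(t)\delta_0$ for $t>\Ti$. Tested against radial $\vp\in C_c^\infty(\R^3\setminus\{0\})$, with $\mathcal Q$ in the weak form~\eqref{eq:weak},
\begin{equation}\label{eq:cond}
 \partial_tf=\mathcal Q(f)+2n\,\nabla\cdot\Big(|v|^\gamma\big(\theta\nabla f+vh(f)\big)\Big),\qquad
 \theta(t)=\frac{\int|v|^{2+\gamma}h(f)}{(3+\gamma)\int|v|^\gamma f}.
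\end{equation}

\item\label{S3} \emph{Entropy inequality.} There are $d\in L^1(0,\infty)$ and $C$ such that $D(f(t))\le d(t)$ and $\cI(f(t))\le C(1+d(t))$ for a.e.\ $t$. For a.e.\ $t'$ and all $t>t'$,
\[
 S(\mu(t))\ge S(\mu(t'))+\int_{t'}^td,\qquad S(\mu(t))\ge S(f_0)+\int_0^td .
\]

\item\label{S4} \emph{The singular terms require an unbounded density.}
\begin{enumerate}[label=(\alph*)]
\item If $0\le t_0<t_1\le\Ti$, $t_1<\infty$, and $f$ is bounded on $(t_0,t_1)\times\R^3$, then $t_1<\Ti$ and $\kappa=0$ a.e.\ on $\tau^{-1}((t_0,t_1])$.
\item For every $\delta>0$ and all sufficiently large $\lambda$ there is $C_\lambda$ such that
\[
 n(t)\le C_\lambda\int_{t-\delta}^t\int(f-\lambda)_+\,\dd v\,\dd t'\qquad\text{for all }t\ge\Ti+\delta .
\]
\end{enumerate}
\end{enumerate}
\end{definition}

\begin{remark}
Since $\nabla V[g(s)]$ vanishes at $\bar v(s)$, equation~\eqref{eq:geq} says that
\[
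 \partial_sg=\tau'(s)\,\mathcal Q(g)+\kappa(s)\,\Lambda_{\bar v(s)}g .
\]
The last term is the angular diffusion caused by a peak which carries no mass but contributes to $\int f^2$. On an interval where $\tau$ is constant, it describes a jump in physical time. By \ref{S4}, $f$ solves~\eqref{eq:L} in the usual weak sense on any open time interval on which it is bounded.

For $\gamma=0$, equation~\eqref{eq:cond} reduces to $\partial_tf=2m\nabla\cdot(\theta(t)\nabla f+vh(f))$. An energy-conserving version of~\eqref{eq:KQ} of this type was considered formally in~\cite{SSC}.
\end{remark}

\begin{theorem}[Global existence]\label{thm:ex}
Let $0\le\gamma\le1$. Every $f_0$ as in Definition~\ref{def:sol} is the datum of a solution. If $f_0$ is bounded, the solution can be chosen such that, for some $t_1>0$, one has $\Ti>t_1$ and $\kappa=0$ a.e.\ on $\tau^{-1}([0,t_1])$.
\end{theorem}

\begin{theorem}[Isotropisation, condensation and relaxation]\label{thm:long}
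Let $0\le\gamma\le1$ and let $\mu$ be any solution. Then, as $t\to\infty$,
\[
 \mu(t)\to\mu_\infty\ \text{ weakly},\qquad\int|v|^2\,\dd|\mu(t)-\mu_\infty|\to0,\qquad S(\mu(t))\to S(\mu_\infty).
\]
\begin{enumerate}[label=\normalfont(\roman*)]
\item If $m\le m_c$, then $\mu(t)\to\mu_\infty$ in total variation.
\item If $m>m_c$, then $\Ti<\infty$. Moreover, there is a set $\mathcal N\subset(0,\infty)$ of finite Lebesgue measure such that
\[
 n(t)\to m-m_c,\qquad\|f(t)-F_0\|_{L^1}\to0\qquad\text{as }t\to\infty,\ t\notin\mathcal N .
\]
In particular, a condensate is present at all times outside a set of finite measure.
\end{enumerate}
\end{theorem}

We shall use some elementary properties of the entropy. For every $\delta>0$ one has $0\le\Phi(r)\le\delta r^{3/4}+C_\delta b(r)$, and $\int_Bf^{3/4}\le(\int\jb v^2f)^{3/4}(\int_B\jb v^{-6})^{1/4}$ for every Borel set $B$. Hence, under a uniform bound on mass and energy, $S$ is bounded, $S$ is continuous with respect to a.e.\ convergence of densities, and
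\begin{equation}\label{eq:nondeg}
 S(f)\ge S_0>0\quad\Longrightarrow\quad\int b(f)\ge\underline m=\underline m(S_0)>0 .
\end{equation}
Under the same bound $S$ is weakly upper semicontinuous, because $\Phi$ is concave and sublinear~\cite{DT}.

\subsection{Approximate problems}

For the rest of this section, $\mu_0$ is a measure with mass $m$, momentum $0$, energy $E<\infty$ and $S(\mu_0)>0$. By restricting $\mu_0$ to large balls and mollifying, we find $f_{0,\ve}\in C_c^\infty$ with $0\le f_{0,\ve}\le1/\ve$ which converge weakly to $\mu_0$, together with their energies. They also converge a.e.\ to the density of the absolutely continuous part of $\mu_0$, so $S(f_{0,\ve})\to S(\mu_0)$. They are radial if $\mu_0$ is radial, uniformly bounded if $\mu_0\in L^\infty$, and convergent in $L^1$ if $\mu_0\in L^1$. We may assume that their masses, energies and entropies are at least half of those of $\mu_0$.

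Define $h_\ve$ by $h_\ve(0)=0$, $h_\ve'(0)=1$ and $h_\ve''(r)=2\chi(\ve r)$. It is convex, equals $h$ on $[0,1/\ve]$, and satisfies
\begin{equation}\label{eq:heps}
 r\big(1+\min\{r,1/\ve\}\big)\le h_\ve(r)\le\min\{h(r),5r/\ve\}.
\end{equation}
Let $\Phi_\ve''=-1/h_\ve$ with $\Phi_\ve=\Phi$ on $[0,1/\ve]$, and let $b_\ve=e^{-\Phi_\ve'}$. Then $0\le\Phi'-\Phi_\ve'\le\ve\log_+(\ve r)$, whence
\begin{equation}\label{eq:Phieps}
 0\le\Phi-\Phi_\ve\le4\ve r^{5/4},\qquad b\le b_\ve\le b\max\{1,\ve r\}^\ve,\qquad b_\ve\le h_\ve .
\end{equation}
Put $S_\ve(f)=\int\Phi_\ve(f)$ and
\[
 D_\ve(f)=2\iint|z|^\gamma\,\frac{h_\ve}{b_\ve}(f)\,\frac{h_\ve}{b_\ve}(f_*)\,\big|\cR\sqrt{b_\ve(f)b_\ve(f_*)}\big|^2 .
\]

\begin{proposition}\label{p:approx}
There is $f_\ve\ge0$, with $\jb v^pf_\ve\in C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$ for all $p$, which solves
\[
 \partial_tf_\ve=\nabla\cdot\big(A\nabla f_\ve+h_\ve(f_\ve)\nabla V\big),\qquad A=a*h_\ve(f_\ve),\quad V=V[f_\ve],\quad f_\ve(0)=f_{0,\ve}.
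\]
It conserves mass, momentum and energy, and it is radial if $f_{0,\ve}$ is. There is $d_\ve\ge0$ such that, for all $t'<t$,
\[
 S_\ve(f_\ve(t))\ge S_\ve(f_\ve(t'))+\int_{t'}^td_\ve,
\]
and such that, at almost every time,
\[
 D_\ve(f_\ve)\le d_\ve,\qquad J_\ve:=\int\frac{\nabla f_\ve\cdot A\nabla f_\ve}{h(f_\ve)}\le d_\ve+C .
\]
\end{proposition}

Since $h_\ve$ is globally Lipschitz, this can be proved along the lines of~\cite{DV,Bag}. The details are in the Appendix. As $S(f_\ve(t))\ge S_\ve(f_\ve(t))\ge S(f_{0,\ve})$, we obtain from~\eqref{eq:nondeg} and the boundedness of $S$ that
\begin{equation}\label{eq:basic}
 \int b(f_\ve(t))\ge\underline m,\qquad\int_0^\infty d_\ve\le C,\qquad\int_0^tJ_\ve\le C(1+t).
\end{equation}

Let $\beta$ have a Lipschitz derivative and $\beta(0)=0$, and let $\vp$ be $C^2$ with derivatives of polynomial growth. Testing the equation for $f=f_\ve$ with $\beta'(f)\vp$ gives
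\begin{equation}\label{eq:ren}
\begin{split}
 \frac{\dd}{\dd t}\int\beta(f)\vp={}&-\int\vp\,\beta''(f)\nabla f\cdot A\nabla f-\int\nabla\beta(f)\cdot A\nabla\vp\\
 &-\int B_\beta(f)\nabla V\cdot\nabla\vp+\int P_\beta(f)\,\vp\,\Delta V,
\end{split}
\end{equation}
where $B_\beta(r)=\int_0^r\beta'h_\ve'$ and $P_\beta(r)=\int_0^r\beta''h_\ve$. The second term on the right equals $\iint\beta(f(v))\Lambda_w\vp(v)h_\ve(f(w))\,\dd v\,\dd w$.

\subsection{Uniform estimates}

Let $\xi_\ve(t)$ be the minimum point of the strictly convex function $\Pi(w)=\int\jb{v-w}\,b(f_\ve(t,v))\,\dd v$. This is a centre of the gas which ignores concentrations. Put
\[
 \omega_\ve(t)=\int\jb w^{2+\gamma}h_\ve(f_\ve)\,\dd w,\qquad\Theta_\ve(t)=\int|w-\xi_\ve|^2\jb w^\gamma h_\ve(f_\ve)\,\dd w .
\]
The next lemma shows that the entropy production controls $\Theta_\ve$, so that $h_\ve(f_\ve)$ can accumulate only at the centre. The use of moments of $z\times\nabla$ is in the spirit of~\cite{Des}.

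\begin{lemma}[Coercivity]\label{l:coer}
We have $A\ge c\jb v^\gamma I$, $c\jb v^\gamma I\le\nabla^2V\le C\jb v^\gamma I$ and $|\xi_\ve|\le C$. The curve $\xi_\ve$ is locally absolutely continuous, and for a.e.\ $t$
\begin{equation}\label{eq:coer}
 \Theta_\ve+\int|\nabla b(f_\ve)|^2\le CJ_\ve,\qquad|\xi_\ve'|\le C\big(1+J_\ve+(\omega_\ve J_\ve)^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $f=f_\ve$ and $b=b(f)$, so that $b\le\min\{1,f\}$. Choose $R$ with $\int_{B_R}b\ge3\underline m/4$, and $\delta>0$ with $2\pi R\delta^2\le\underline m/4$. Let $|e|=1$. The points $w\in B_R$ at distance at least $\delta$ from the line $v+\R e$ carry $b$-mass at least $\underline m/2$. At these points $|z\times e|\ge\delta$ and $|z|\ge c\jb v$. Since $e\cdot a(z)e=|z|^\gamma|z\times e|^2$ and $\nabla^2V=2\int|z|^\gamma(I+\gamma z\otimes z/|z|^2)f_*$, the bounds on $A$ and $\nabla^2V$ follow. Next, $\underline m|w|-C\le\Pi(w)$ and $\Pi(0)\le C$, so $|\xi_\ve|\le C$. Also $\nabla^2\Pi(w)\ge\big(\int\jb{v-w}^{-3}b\big)I$, so $\Pi$ is uniformly convex on bounded sets.

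We have $J_\ve=\int h_\ve(f(w))Q(w)\,\dd w$ with $Q$ as in the introduction, and $|\nabla b|^2\le b|\nabla f|^2/h(f)$. In particular $\int|\nabla b|^2\le CJ_\ve$. For a vector field $X(v)$, integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:curl}
 \Big|\int b\,z\cdot\operatorname{curl}X\,\dd v\Big|^2=\Big|\int(z\times\nabla b)\cdot X\,\dd v\Big|^2\le Q(w)\int b\,|X|^2|z|^{-\gamma}\,\dd v .
\end{equation}
For $X=e\times z/\jb z$ we have $z\cdot\operatorname{curl}X=2e\cdot z/\jb z$, hence $|\nabla\Pi(w)|^2\le CQ(w)$. Thus $Q(w)\ge c|w-\xi_\ve|^2$ for $w$ in any fixed ball. For $|w|\ge4R$ take $e=-w/|w|$ and $X=\chi(|v|/R)\,e\times v$. On the support of $X$ we have $z\cdot e\ge|w|/2$, so
\[
 \int b\,z\cdot\operatorname{curl}X\ge|w|\Big(\int_{B_R}b-C\int_{|v|>R}b\Big)\ge\frac{\underline m}2|w|
\]
after enlarging $R$. The last integral in~\eqref{eq:curl} is at most $C|w|^{-\gamma}$. Altogether $Q(w)\ge c|w-\xi_\ve|^2\jb w^\gamma$ for all $w$, and so $\Theta_\ve\le CJ_\ve$.

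Finally, use~\eqref{eq:ren} with $\beta(r)=b(r)$ and with a test function satisfying $|\vp|+\jb v|\nabla\vp|\le C$. We have $|b''|h\le1$ and $|B_\beta(r)|,|P_\beta(r)|\le r$. So the first term is at most $CJ_\ve$ in modulus, and the last two are bounded. The second is at most
\[
 \int h_\ve(f(w))\,Q(w)^{1/2}\Big(\int b\,|z|^{2+\gamma}|\nabla\vp|^2\dd v\Big)^{1/2}\dd w\le C(\omega_\ve J_\ve)^{1/2}.
\]
Therefore
\begin{equation}\label{eq:dtb}
 \Big|\frac{\dd}{\dd t}\int b(f_\ve)\vp\Big|\le C\big(1+J_\ve+(\omega_\ve J_\ve)^{1/2}\big).
\end{equation}
With $\vp=(v-w)_i/\jb{v-w}$ this bounds $\partial_t\nabla\Pi(w)$ uniformly for bounded $w$. The uniform convexity of $\Pi$ then gives the bound on $\xi_\ve'$.
\end{proof}

The measures $|v|^2f_{0,\ve}$ are tight. So there is a smooth function $\Psi$ on $[0,\infty)$, with $\Psi(0)=1$ and with $\Psi'\ge1$ concave and increasing to infinity, such that $W(v)=\Psi(|v|^2)$ satisfies $\sup_\ve\int Wf_{0,\ve}<\infty$.

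\begin{lemma}[Tails]\label{l:tail}
For all $t$,
\[
 \int Wf_\ve(t)+\int_0^t\!\!\int\Psi'(|v|^2)|v|^2\jb v^\gamma h_\ve(f_\ve)\le C\exp\Big(C\int_0^t\omega_\ve\Big).
\]
If $f_\ve$ is radial, then $\xi_\ve=0$, and $\omega_\ve$ may be replaced by $\Theta_\ve$.
\end{lemma}

\begin{proof}
Concavity of $\Psi'$ gives $0\le x\Psi''(x)\le\Psi'(x)$ and $(1+x)\Psi'(x)\le C\Psi(x)$. By~\eqref{eq:rad} and $\gamma\le1$ we get $|\Lambda_wW(v)|\le CW(v)\jb w^{2+\gamma}$. Lemma~\ref{l:coer} and $|\nabla V(0)|\le C$ give $\nabla V\cdot\nabla W\ge c\Psi'|v|^2\jb v^\gamma-C$. Now use~\eqref{eq:ren} with $\beta(r)=r$, $\vp=W$, and apply Gronwall's lemma. In the radial case we use~\eqref{eq:radup} instead, and the term $-C$ is absent because $\nabla V(0)=0$.
\end{proof}

\begin{lemma}[Entropy in the limit]\label{l:ent}
Let $0\le T\le\infty$, suppose that $f_\ve\to f$ a.e.\ in $(0,T)\times\R^3$, and put $d=\liminf d_\ve$. Then $D(f)\le d$ and $\cI(f)\le C(1+d)$ a.e.\ in $(0,T)$. If $t_\ve\to t\le T$, $t<\infty$, and $f_\ve(t_\ve)\to\nu$ weakly, then
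\[
 S(\nu)\ge S(\mu_0)+\int_0^td,\qquad S(\nu)\ge S(f(t'))+\int_{t'}^td
\]
for all $t'<t$ outside a null set which does not depend on $t$ or $\nu$.
\end{lemma}

\begin{proof}
Fix a time at which $f_\ve\to f$ a.e.\ in $\R^3$ and $d<\infty$. The bound on $\cI$ follows from~\eqref{eq:coer} and Fatou's lemma. By~\eqref{eq:Phieps}, $b_\ve(f_\ve)\to b(f)$ in $L^1_{\rm loc}$, while the weights $(h_\ve/b_\ve)(f_\ve)\ge1$ converge a.e.\ to $(1+f)^2$. Along a subsequence realising $d$, the $\cR$-derivatives in $D_\ve$ therefore converge weakly in $L^2_{\rm loc}(\{v\ne w\})$ to the one in $D$. Egorov's theorem and weak lower semicontinuity give $D(f)\le d$.

The entropy inequalities follow from Proposition~\ref{p:approx} and the continuity properties of $S$, once we know that $S(f_\ve)-S_\ve(f_\ve)\to0$ locally uniformly in time. By~\eqref{eq:ren} with $\beta=r^2/2$ and $\vp=1$,
\[
 \frac{\dd}{\dd t}\|f_\ve\|_2^2\le-c\|\nabla f_\ve\|_2^2+\frac C\ve\int\jb v^\gamma f_\ve^2\le-c\|f_\ve\|_6^2+\frac C\ve\|f_\ve\|_6^{6/5}\le C\ve^{-5/2}.
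\]
Here we used the inequalities of Sobolev and H\"older and the bound on $\int\jb v^{5\gamma/4}f_\ve$. Hence, by~\eqref{eq:Phieps}, $S(f_\ve)-S_\ve(f_\ve)\le C\ve\|f_\ve\|_2^{1/2}\le C\ve^{3/8}(1+t)^{1/4}$.
\end{proof}

\subsection{A maximum principle over levels}

The next lemma shows that mass cannot stay at very high levels of $f_\ve$ unless the intermediate levels are occupied as well. It may be viewed as a discrete substitute for comparison by symmetrisation~\cite{Tal}. For $\lambda>0$ define $\beta_\lambda$ by $\beta_\lambda(0)=0$ and $\beta_\lambda'(r)=\min\{(r/\lambda-1)_+,1\}$, and let $\Gamma_\lambda=\beta_\lambda-\beta_{2\lambda}$. The function $\Gamma_\lambda$ is non-decreasing, and
\begin{equation}\label{eq:beta}
 (r-2\lambda)_+\le\beta_\lambda(r)\le(r-\lambda)_+,\qquad0\le\Gamma_\lambda\le\tfrac32\lambda(\beta_\lambda')^2,\qquad\Gamma_{\lambda/2}(\lambda)=\lambda/4 .
\end{equation}
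Put $U_\lambda(t)=\int\beta_\lambda(f_\ve(t))$ and $X_\lambda=U_\lambda-\lambda^{-3/2}$.

\begin{lemma}\label{l:level}
For $\lambda\ge1$ we have $U_\lambda'\le C\lambda$. For each $\delta>0$ there is $\lambda(\delta)$, independent of $\ve$, such that for $\lambda\ge\lambda(\delta)$ and $t\ge\delta$
\begin{equation}\label{eq:level}
 \sup_{j\in\mathbb N_0}X_{2^j\lambda}(t)\le C\lambda\,\big|\mathcal B_\lambda\cap(t-\delta,t)\big|,\qquad
 \mathcal B_\lambda=\Big\{t'\ge0:\int\Gamma_\lambda(f_\ve(t'))\ge\tfrac12\lambda^{-3/2}\Big\}.
\end{equation}
If in addition $f_{0,\ve}\le\lambda$, this holds for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $u=\beta_\lambda'(f_\ve)$. Since $P_{\beta_\lambda}(f_\ve)\le h(2\lambda)u$, identity~\eqref{eq:ren} and Lemma~\ref{l:coer} give
\begin{equation}\label{eq:U}
 U_\lambda'\le-c\lambda\int\jb v^\gamma|\nabla u|^2+C\lambda^2\int\jb v^\gamma u .
\end{equation}
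As $u\le f_\ve/\lambda$, the first claim follows.

Suppose that $X_\lambda\ge\max\{X_{\lambda/2},X_{2\lambda}\}$ at some time. Then $\int\Gamma_{\lambda/2}(f_\ve)\le2\lambda^{-3/2}$ and $\int\Gamma_\lambda(f_\ve)\ge\frac12\lambda^{-3/2}$. With $\Omega=\{f_\ve>\lambda\}$, we deduce from~\eqref{eq:beta} that
\[
 |\Omega|\le8\lambda^{-5/2},\qquad\|u\|_2^2\ge\tfrac13\lambda^{-5/2}.
\]
So $N=\|\jb v^{\gamma/2}u\|_6$ satisfies $N^2\ge|\Omega|^{-2/3}\|u\|_2^2\ge c\lambda^{-5/6}$. Sobolev's inequality gives $\int\jb v^\gamma|\nabla u|^2\ge cN^2-C|\Omega|$. Since $\gamma\le1$ and $\int_\Omega\jb v^2\le C/\lambda$,
\[
 \int\jb v^\gamma u\le N\Big(\int_\Omega\jb v^{3/5}\Big)^{5/6}\le CN\big(|\Omega|^{7/10}\lambda^{-3/10}\big)^{5/6}\le CN\lambda^{-41/24}.
\]
Thus, for $\lambda$ above a fixed threshold and at almost every such time,
\begin{equation}\label{eq:drain}
 U_\lambda'\le-c\lambda N^2+C\lambda^{7/24}N+C\le-c'\lambda^{1/6}.
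\end{equation}

Now let $Y=\sup_{j\ge0}X_{2^j\lambda}$. As $j\to\infty$, $X_{2^j\lambda}\to0$ locally uniformly in time. Hence $Y$ is continuous, $0\le Y\le m$, and on $\{Y>0\}$ it is locally a maximum of finitely many absolutely continuous functions. Almost everywhere on this set, $Y'=U_{2^j\lambda}'$ for a maximising index $j$. If $j\ge1$, then~\eqref{eq:drain} applies at the level $2^j\lambda$. If $j=0$, then $X_\lambda\ge X_{2\lambda}$, so the time belongs to $\mathcal B_\lambda$. Therefore
\[
 Y'\le-c'\lambda^{1/6}+C\lambda\mathbf 1_{\mathcal B_\lambda}\qquad\text{a.e.\ on }\{Y>0\}.
\]
Choose $\lambda(\delta)$ above the threshold and with $c'\lambda(\delta)^{1/6}\delta\ge m$. Integrating from the last zero of $Y$ in $[t-\delta,t]$, or from $t-\delta$ if there is none, gives~\eqref{eq:level}. If $f_{0,\ve}\le\lambda$, then $Y(0)=0$, which gives the last claim.
\end{proof}

\section{The anisotropic phase and isotropisation}\label{sec:aniso}

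In this section $\mu_0=f_0$ is as in Definition~\ref{def:sol}.

\subsection{Passage to the limit}

Let $s_\ve(t)=\int_0^t\omega_\ve$ and let $\tau_\ve$ be its inverse, so that $0<\tau_\ve'\le2/m$. Put
\[
 g_\ve(s)=f_\ve(\tau_\ve(s)),\qquad H^\ve_s=\tau_\ve'(s)\,h_\ve(g_\ve(s)).
\]
Then $\int\jb w^{2+\gamma}\dd H^\ve_s=1$, and $(g_\ve,H^\ve)$ satisfies~\eqref{eq:geq}.

\begin{proposition}\label{p:limit}
Along a subsequence, $\tau_\ve\to\tau$, $g_\ve\to g$ and $H^\ve_s\dd s\to H_s\dd s$, and the limits satisfy \textup{\ref{S1}} and \textup{\ref{S4}(a)} with $\Ti=\tau(\infty)$. Moreover $f_\ve\to f$ a.e.\ in $(0,\Ti)\times\R^3$. If $f_0$ is bounded, the last assertion of Theorem~\ref{thm:ex} holds.
\end{proposition}

\begin{proof}
\emph{Step 1: compactness.} The functions $\tau_\ve$ and $s\mapsto\int\vp g_\ve(s)$, $\vp\in C_c^\infty$, are uniformly Lipschitz. By Lemma~\ref{l:tail}, the measures $\jb v^2g_\ve(s)$ and $\jb w^{2+\gamma}H^\ve_s\dd s$ are tight for $s$ in bounded sets. Along a subsequence, $\tau_\ve\to\tau$ locally uniformly, $g_\ve(s)$ converges weakly to a measure $g(s)$ locally uniformly in $s$, and $H^\ve_s\dd s\to H_s\dd s$ weakly on bounded $s$-intervals. The measures $g(s)$ have mass $m$, momentum $0$ and energy $E$, and $\int\jb w^{2+\gamma}\dd H_s=1$. Both $\nabla V[g_\ve]$ and $G[g_\ve,\vp]$ converge locally uniformly in $(s,w)$, so~\eqref{eq:geq} holds. The function $V[g(s)]$ is uniformly convex, and its minimum point $\bar v(s)$ is bounded and continuous in $s$.

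If $t<\tau(s)$, then $s_\ve(t)<s$ for small $\ve$. If $t>\Ti$, then $s_\ve(t)\to\infty$. For all but countably many $t<\Ti$, the set $\tau^{-1}(t)$ is a single point $s(t)$, and $s_\ve(t)\to s(t)$.

Let $t<\Ti$. By~\eqref{eq:basic}, \eqref{eq:coer} and~\eqref{eq:dtb}, $b(f_\ve)$ is bounded in $L^2(0,t;H^1)$ and $\partial_tb(f_\ve)$ is bounded in $L^1(0,t;H^{-3}_{\rm loc})$. By the Aubin--Lions lemma in the form given in~\cite{Sim}, we may assume that $f_\ve\to f$ a.e.\ in $(0,\Ti)\times\R^3$. By~\eqref{eq:heps},
\[
 \int_0^t\!\!\int_{\{f_\ve>\lambda\}}f_\ve\le\frac{s_\ve(t)}{\min\{\lambda,1/\ve\}},
\]
so the convergence also holds in $L^1((0,t)\times\R^3)$. Hence $f(t)=g(s(t))$ for a.e.\ $t<\Ti$, and we may assume that $f_\ve(t)\to f(t)$ in $L^1$ for a.e.\ such $t$. Fatou's lemma gives
\begin{equation}\label{eq:fatou}
 \int_0^{\tau(s)}\!\!\int\jb v^{2+\gamma}h(f)\le s .
\end{equation}

\emph{Step 2: no singular part.} Write $B_\lambda$, $P_\lambda$ for $B_{\beta_\lambda}$, $P_{\beta_\lambda}$. If $2\lambda\le1/\ve$, then $P_\lambda$ is a bounded Lipschitz function which does not depend on $\ve$, and $P_\lambda(r)\le h(r)\mathbf 1_{\{r>\lambda\}}$. The integral $\int P_\lambda(f_\ve)\jb v^\gamma\dd v$ is bounded uniformly in $\ve$ and $t$, and it converges for a.e.\ $t<\Ti$. Hence, by~\eqref{eq:fatou},
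\begin{equation}\label{eq:P}
 \lim_{\lambda\to\infty}\lim_{\ve\to0}\int_0^{\tau_\ve(s)}\!\!\int P_\lambda(f_\ve)\jb v^\gamma=\lim_{\lambda\to\infty}\int_0^{\tau(s)}\!\!\int P_\lambda(f)\jb v^\gamma=0 .
\end{equation}
Now~\eqref{eq:ren} with $\vp=1$, together with $f_{0,\ve}\to f_0$ in $L^1$, gives
\begin{equation}\label{eq:ui}
 \lim_{\lambda\to\infty}\limsup_{\ve\to0}\,\sup_{s'\le s}\int\beta_\lambda(g_\ve(s'))=0 .
\end{equation}
So $g(s)\in L^1$ for every $s$.

\emph{Step 3: identification of $H$.} For $2\lambda\le1/\ve$ we have $h_\ve=h^\lambda+B_\lambda$, where $h^\lambda(r)=\int_0^r(1-\beta_\lambda')h'$ is bounded and increases to $h$ as $\lambda\to\infty$. For $\vp\in C_c([0,\infty)\times\R^3)$, dominated convergence and the substitution $t=\tau(s)$ give
\[
 \iint\vp\,\tau_\ve'h^\lambda(g_\ve)\,\dd w\,\dd s=\iint\vp(s_\ve(t),w)\,h^\lambda(f_\ve)\,\dd w\,\dd t\ \longrightarrow\ \iint\vp\,\tau'h^\lambda(g)\,\dd w\,\dd s .
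\]
Therefore, against such test functions,
\begin{equation}\label{eq:defect}
 \tilde H:=\big(H_s-\tau'h(g)\big)\dd s=\lim_{\lambda\to\infty}\lim_{\ve\to0}\tau_\ve'B_\lambda(g_\ve)\,\dd w\,\dd s\ \ge0 .
\end{equation}
Let $0\le\vp\in C_c^\infty((0,\infty)\times\R^3)$. Writing~\eqref{eq:ren} in the variable $s$ and dropping the first term on its right-hand side, we get
\[
 \iint\tau_\ve'B_\lambda(g_\ve)\nabla V\cdot\nabla\vp\le\iint\beta_\lambda(g_\ve)\Big(\partial_s\vp+\int\Lambda_w\vp\,H_s^\ve(\dd w)\Big)+\iint\tau_\ve'P_\lambda(g_\ve)\,\vp\,\Delta V .
\]
The bracket is bounded. By~\eqref{eq:P} and~\eqref{eq:ui} it follows that $\int\nabla V[g]\cdot\nabla\vp\,\dd\tilde H\le0$. This inequality contains no derivative in $s$, and $\jb w^{2+\gamma}$ is $\tilde H$-integrable on bounded $s$-intervals. So it extends by approximation to $\vp=\eta(s)|v-\bar v(s)|^2$ with $0\le\eta\in C_c(0,\infty)$. For this choice $\nabla V\cdot\nabla\vp\ge c\eta|v-\bar v|^2$. Hence $\tilde H$ is carried by the graph of $\bar v$, which proves~\eqref{eq:H}.

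\emph{Step 4: bounded densities.} Let $f$ be bounded on $(t_0,t_1)\times\R^3$, as in \ref{S4}(a). Fix $0<\delta<(t_1-t_0)/2$ and $\lambda\ge\lambda(\delta)$ with $f\le\lambda$ there. Then $U_\lambda(t)\to0$ as $\ve\to0$ for a.e.\ $t\in(t_0,t_1)$. Since $U_\lambda'\le C\lambda$, there is $\delta'>0$ such that $U_\lambda<\frac12\lambda^{-3/2}$ on $[t_0+\delta,t_1+\delta']$ for all small $\ve$. This interval does not meet $\mathcal B_\lambda$. By Lemma~\ref{l:level},
\[
 U_{2^j\lambda}\le(2^j\lambda)^{-3/2}\qquad\text{on }I=[t_0+2\delta,t_1+\delta'],\ \text{ for all }j\ge0 .
\]
Thus $|\{f_\ve(t)>r\}|\le Cr^{-5/2}$ for large $r$, and $h_\ve(f_\ve)$ is bounded in $L^\infty(I;L^1\cap L^{9/8})$. By~\eqref{eq:defect}, $\kappa=0$ a.e.\ on the preimage under $\tau$ of the interior of $I$. Moreover $\omega_\ve\le C(\int h_\ve(f_\ve)+\Theta_\ve)$ is bounded in $L^1(I)$. As $s_\ve(t_0+2\delta)$ is bounded, so is $s_\ve(t_1+\delta')$, and hence $\Ti\ge t_1+\delta'$. Letting $\delta\to0$ proves \ref{S4}(a).

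If $f_0$ is bounded, take $\lambda\ge\lambda(1)$ with $f_{0,\ve}\le\lambda$. Then $U_\lambda(t)\le C\lambda t$. By the last claim of Lemma~\ref{l:level} the same argument applies on some interval $[0,\delta']$, including its left endpoint.
\end{proof}

\subsection{Convergence to an isotropic state}

\begin{proposition}[Isotropisation]\label{p:iso}
Suppose that $\Ti<\infty$. As $s\to\infty$, $g(s)$ converges weakly to a radial measure $\mi$ with mass $m$ and energy $E$.
\end{proposition}

\begin{proof}
Constants may depend on $\Ti$.

\emph{Step 1: a slowly moving centre.} We claim that there is a bounded Lipschitz curve $\xi(s)$ such that
\begin{equation}\label{eq:q}
 q(s):=\Big(|\xi'(s)|^2+\int|w-\xi(s)|^2\jb w^\gamma\dd H_s\Big)^{1/2}\quad\text{belongs to }(L^2\cap L^\infty)(0,\infty).
\end{equation}
Let $\eta_\ve(s)=\int_0^{\tau_\ve(s)}(1+J_\ve)\,\dd t$ and $\hat\xi_\ve=\xi_\ve\circ\tau_\ve$. Fix $L>0$. By~\eqref{eq:basic}, $\eta_\ve(L+1)\le C$ for small $\ve$, with $C$ independent of $L$. By~\eqref{eq:coer} and the Cauchy--Schwarz inequality,
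\[
 |\hat\xi_\ve(s')-\hat\xi_\ve(s)|^2\le C\big(\eta_\ve(s+1)-\eta_\ve(s)\big)\qquad\text{for }s\le L,\ s\le s'\le s+1 .
\]
The integral of the right-hand side over $s\in(0,L)$ is at most $C\eta_\ve(L+1)$. Also
\[
 \int_0^L\!\!\int|w-\hat\xi_\ve|^2\jb w^\gamma\dd H^\ve_s\,\dd s=\int_0^{\tau_\ve(L)}\Theta_\ve\,\dd t\le C\eta_\ve(L).
\]
The averages $\bar\xi_\ve(s)=\int_s^{s+1}\hat\xi_\ve$ are uniformly bounded and uniformly Lipschitz, and by the last two estimates
\[
 \int_0^L\Big(|\bar\xi_\ve'|^2+\int|w-\bar\xi_\ve|^2\jb w^\gamma\dd H_s^\ve\Big)\dd s\le C .
\]
Any locally uniform limit $\xi$ of $\bar\xi_\ve$ satisfies~\eqref{eq:q}.

Put $\nu(s)=\jb{\xi(s)}^{-2-\gamma}\in[c,1]$ and $\ell(s)=\int(w-\xi(s))\,\dd H_s$. The normalisation in~\eqref{eq:H} gives
\begin{equation}\label{eq:nu}
 H_s(\R^3)\le1,\qquad|H_s(\R^3)-\nu(s)|+|\ell(s)|\le Cq(s).
\end{equation}

\emph{Step 2: limit points are radial.} Let $s_j\to\infty$. Along a subsequence $\xi(s_j)\to\xi_\infty$, and $g(s_j+s)\to\tilde\mu(s)$ weakly, locally uniformly in $s\in\R$. By~\eqref{eq:q}, $\xi(s_j+\cdot)\to\xi_\infty$ locally uniformly. If $\vp\in C_c^\infty(\R^3\setminus\{\xi_\infty\})$, then
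\[
 G[g,\vp](w)=\int g\,\Lambda_{\xi_\infty}\vp+O\big(|w-\xi_\infty|+|w-\xi_\infty|^{2+\gamma}\big).
\]
Hence~\eqref{eq:geq}, \eqref{eq:q} and~\eqref{eq:nu} give
\[
 \frac{\dd}{\dd s}\int\vp\,\dd\tilde\mu=\nu_\infty\int\Lambda_{\xi_\infty}\vp\,\dd\tilde\mu\quad\text{on }\R,\qquad\nu_\infty=\jb{\xi_\infty}^{-2-\gamma}.
\]
In polar coordinates about $\xi_\infty$, take $\vp=\vp_0(r)Y_l\exp(\nu_\infty l(l+1)r^\gamma s)$, where $\vp_0\in C_c^\infty(0,\infty)$ and $Y_l$ is a spherical harmonic of degree $l\ge1$. Then $\int\vp\,\dd\tilde\mu$ does not depend on $s$ and tends to $0$ as $s\to-\infty$. So $\tilde\mu(0)$ is radial about $\xi_\infty$. It has mass $m$ and momentum $0$, hence $\xi_\infty=0$. We have shown that $\xi(s)\to0$ and that every limit point of $g(s)$ is radial.

\emph{Step 3: a corrected test function.} Put $x=v-\xi(s)$, $y=w-\xi(s)$, $r=|x|$ and $\hat x=x/r$. Let $\vp_0\in C_c^\infty(0,\infty)$ vanish on $(0,r_0)$ and satisfy $|\vp_0^{(j)}(r)|\le Mr^{2-j}$ for $0\le j\le3$. In this step, constants depend on $\vp_0$ only through $M$ and $r_0$. The derivative of $\int\vp_0(r)g$ contains terms of order $q$, which need not be integrable. We remove them by perturbing the test function, as in homogenisation~\cite{Ev}. Let $\vp=\vp_0(r)+\vp_1$, where $\vp_1=\zeta(s,r)\cdot\hat x$ and
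\[
 \zeta(s,r)=-\vp_0'(r)\int_s^\infty\big(\xi'(s')+2r^\gamma\ell(s')\big)\exp\Big(-2r^\gamma\int_s^{s'}\nu\Big)\dd s' .
\]
Then
\begin{equation}\label{eq:zeta}
 \partial_s\zeta-2\nu r^\gamma\zeta=\vp_0'(r)\,(\xi'+2r^\gamma\ell).
\end{equation}
Let $Z(s)=\sup_{L>0}\frac1L\int_s^{s+L}q$. This function is bounded, $q\le Z$ a.e., and $Z\in L^2(0,\infty)$ by the Hardy--Littlewood maximal inequality. For $j=0,1,2$,
\[
 |r^j\partial_r^j\zeta|\le Cr\int_s^\infty r^\gamma e^{-cr^\gamma(s'-s)}q(s')\,\dd s'\le CrZ(s).
\]
So $|\vp_1|/r+|\nabla\vp_1|+r|\nabla^2\vp_1|\le CZ$. For each fixed $\vp_0$, the first inequality also shows that $\sup_r|\zeta(s,r)|\to0$ as $s\to\infty$.

We work in the variables $x,y$. From~\eqref{eq:rad}, distinguishing $|y|\le r/2$ and $|y|>r/2$,
\[
 \Lambda_y\vp_0=-2r^\gamma\vp_0'(r)\,\hat x\cdot y+O\big(r^\gamma|y|^2\jb y^\gamma\big).
\]
Next, $\Lambda_0\vp_1=-2r^\gamma\vp_1$. Between $x$ and $x-y$, the increments of $a$ and $\nabla\cdot a$ are at most $C|y|(r+|y|)^{1+\gamma}$ and $C|y|(r+|y|)^\gamma$ respectively. Hence
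\[
 \Lambda_y\vp_1=-2r^\gamma\vp_1+O\big(Zr^\gamma(|y|+|y|^{2+\gamma})\big).
\]
Finally, the derivative of $\vp$ with respect to $s$ at fixed $v$ is $(\partial_s\zeta-\vp_0'\xi')\cdot\hat x+O(qZ)$. We integrate the two expansions against $H_s$ and use~\eqref{eq:nu}. The leading terms cancel by~\eqref{eq:zeta}, and we are left with
\[
 \Big|\partial_s\vp+\int\Lambda_w\vp\,H_s(\dd w)\Big|\le CZ^2\jb v^{1+\gamma}.
\]
Since $\nabla\vp(w)=0$ for $|y|<r_0$, we also have $|\nabla V(w)\cdot\nabla\vp(w)|\le C|y|^2\jb w^\gamma$. As $1+\gamma\le2$, equation~\eqref{eq:geq} yields
\begin{equation}\label{eq:corr}
 \Big|\frac{\dd}{\dd s}\int\vp\,g\Big|\le CZ^2\in L^1(0,\infty).
\end{equation}

\emph{Step 4: conclusion.} By~\eqref{eq:corr}, and because $\zeta\to0$ and $\xi\to0$, the integral $\int\vp_0(|v|)g(s)$ converges as $s\to\infty$ for every $\vp_0\in C_c^\infty(0,\infty)$. A radial measure of mass $m$ is determined by these integrals. So $g(s)$ has a single limit point $\mi$.

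Now take $\vp_0=r^2(1-\chi(r/R))\chi(r/R')$ with $1\le R<R'$. Here $r_0=1$, and $M$ is independent of $R$ and $R'$. We have $|\int\vp_1g|\le C\int_{r>R}r\,g\le C/R$. Integrating~\eqref{eq:corr} and letting $R'\to\infty$, we obtain for $s\ge s_0$
\[
 \int_{r>2R}r^2g(s)\le\int_{r>R}r^2g(s_0)+\frac CR+C\int_{s_0}^\infty Z^2 .
\]
The right-hand side is small if first $s_0$ and then $R$ are chosen large. So the measures $|v|^2g(s)$ are tight, and $\mi$ has energy $E$.
\end{proof}

\section{The isotropic phase and global existence}\label{sec:iso}

\begin{proposition}\label{p:radial}
Let $\mu_0$ be a radial measure with mass $m$, energy $E<\infty$ and $S(\mu_0)>0$. Along a subsequence, $f_\ve(t)\to\mu(t)$ weakly for every $t\ge0$. The curve $\mu$ is radial and weakly continuous, it conserves mass and energy, and $\mu(0)=\mu_0$. For $t>0$ it has the form $f(t)+n(t)\delta_0$, and $f_\ve\to f$ a.e.\ in $(0,\infty)\times\R^3$. Equation~\eqref{eq:cond} holds, and so does \textup{\ref{S4}(b)} with $\Ti$ replaced by $0$.
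\end{proposition}

\begin{proof}
Here $\xi_\ve=0$ and $\Theta_\ve\ge E/2$. Put $\Sigma_\ve(t)=\int_0^t\Theta_\ve$. By~\eqref{eq:basic} and~\eqref{eq:coer}, $\Sigma_\ve(t)\le C(1+t)$. By~\eqref{eq:radup},
\begin{equation}\label{eq:dtf}
 \Big|\frac{\dd}{\dd t}\int\vp f_\ve\Big|\le C\|\nabla^2\vp\|_\infty\Theta_\ve
\end{equation}
for radial $\vp\in C_c^\infty$. Averaging over rotations extends this to all $\vp\in C_c^\infty$.

\emph{Step 1: estimates away from the origin.} Let $\phi\in C_c^\infty(\R^3\setminus\{0\})$ be radial with $0\le\phi\le1$, and let $u=f_\ve\phi^2$. In this step constants depend on $\phi$. With $\hat v=v/|v|$, we have on the support of $\phi$
\[
 c\,\Theta_\ve\le\hat v\cdot A\hat v=\int|v-w|^\gamma|\hat v\times w|^2h_\ve(f_\ve(w))\,\dd w\le C\Theta_\ve .
\]
For the lower bound, restrict the integral to $v\cdot w\le0$ and use radial symmetry. Now apply~\eqref{eq:ren} with $\beta=r^2/2$ and $\vp=\phi^4$. Since $0\le B_\beta,P_\beta\le rh_\ve$ and all gradients are parallel to $\hat v$,
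\begin{align*}
 \frac12\frac{\dd}{\dd t}\|u\|_2^2&\le-\int\nabla u\cdot A\nabla u+\int f_\ve^2\,\nabla\phi^2\cdot A\nabla\phi^2+C\int f_\ve h_\ve(f_\ve)\phi^3\\
 &\le\Theta_\ve\big(-c\|\nabla u\|_2^2+C\|u\|_\infty\big).
\end{align*}
As $u$ is radial and supported in a fixed annulus, $\|u\|_2^2\le m\|u\|_\infty\le C\|\nabla u\|_2$. Hence
\[
 \frac{\dd}{\dd t}\|u\|_2^2+c\,\Theta_\ve\|\nabla u\|_2^2\le\Theta_\ve\big(C-c\|u\|_2^4\big).
\]
Using $\Sigma_\ve$ as the time variable, we conclude that
\begin{equation}\label{eq:L2loc}
 \|f_\ve(t)\phi^2\|_2^2\le C\big(1+\Sigma_\ve(t)^{-1}\big).
\end{equation}
It also follows that $u$ is bounded in $L^2_{\rm loc}((0,\infty);H^1)$. By~\eqref{eq:dtf} and the Aubin--Lions lemma we may assume that $f_\ve\to f$ a.e.\ and in $L^2_{\rm loc}((0,\infty)\times(\R^3\setminus\{0\}))$. Then $h_\ve(f_\ve)\to h(f)$ in $L^1_{\rm loc}$ on the same set.

\emph{Step 2: continuity in time.} We show that the functions $\Sigma_\ve$ are equicontinuous on each interval $[0,T]$. Fix $\rho_0>0$ with $|B_{2\rho_0}|\le\underline m/2$, so that $\int_{|v|>2\rho_0}f_\ve\ge\underline m/2$. For $\rho\le\rho_0$ define $\vp$ by $\vp(0)=0$ and $\nabla\vp=2(1-\chi(|v|/\rho))v$. By~\eqref{eq:radlow},
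\[
 \frac{\dd}{\dd t}\int\vp f_\ve\ge c\,\Theta_\ve-C\int_{|w|>\rho}|w|^2\jb w^\gamma h_\ve(f_\ve),
\]
with constants independent of $\rho$. Since $0\le|v|^2-\vp\le4\rho^2$ and the energy is conserved, the oscillation of $\int\vp f_\ve$ in time is at most $4m\rho^2$.

Let $I\subset[0,T]$ be an interval and let $\eta>0$. The part of $I$ where $\Sigma_\ve<\eta$ contributes at most $\eta$ to $\int_I\Theta_\ve$. We integrate the last inequality over the rest of $I$, using~\eqref{eq:L2loc} for $\rho<|w|<R$ and Lemma~\ref{l:tail} for $|w|\ge R$. This gives
\[
 \int_I\Theta_\ve\le\eta+C\rho^2+\frac{C_T}{\Psi'(R^2)}+C_{\rho,R}(1+\eta^{-1})|I|,
\]
which proves equicontinuity.

By~\eqref{eq:dtf} and the Arzel\`a--Ascoli theorem, $f_\ve(t)\to\mu(t)$ weakly along a subsequence, locally uniformly in $t\ge0$. The limit is weakly continuous, and it has energy $E$ by Lemma~\ref{l:tail}. By~\eqref{eq:L2loc}, $\mu(t)=f(t)+n(t)\delta_0$ for every $t>0$. Since $S(\mu(t))\ge S(\mu_0)$, \eqref{eq:nondeg} gives $\int|v|^\gamma f(t)\ge c$ for all $t>0$.

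\emph{Step 3: the equation.} By Steps 1 and 2 and Lemma~\ref{l:tail}, along a further subsequence,
\[
 |w|^2\jb w^\gamma h_\ve(f_\ve)\,\dd w\,\dd t\ \longrightarrow\ |w|^2\jb w^\gamma h(f)\,\dd w\,\dd t+\delta_0(\dd w)\,\sigma(\dd t)
\]
weakly on bounded time intervals, for some measure $\sigma$ without atoms.

Let $\vp\in C_c^\infty(\R^3\setminus\{0\})$ be radial, with $\nabla\vp=\psi v$. In $G[f_\ve,\vp](w)$ we may replace $\Lambda_w\vp$ by its average over the sphere of radius $|w|$. Inserting $|v-w|^\gamma=|v|^\gamma(1-\gamma v\cdot w/|v|^2)+O(|w|^2)$ in~\eqref{eq:rad}, we find that for small $w$ this average is
\[
 \tfrac23|w|^2|v|^\gamma\big((3+\gamma)\psi+|v|\psi'\big)+O(|w|^3)=\tfrac23|w|^2\,\nabla\cdot(|v|^\gamma\nabla\vp)+O(|w|^3).
\]
So the functions $G[f_\ve(t),\vp](w)/(|w|^2\jb w^\gamma)$ extend continuously to $w=0$. They are uniformly bounded and converge locally uniformly in $(t,w)$. Since $G[\mu,\vp]=G[f,\vp]-2n|w|^\gamma w\cdot\nabla\vp$, we obtain the following identity of measures in time:
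\begin{equation}\label{eq:sigma}
 \dd\!\int\vp f=\Big(\int\big(G[f,\vp]-2n|w|^\gamma w\cdot\nabla\vp\big)h(f)\,\dd w\Big)\dd t+\frac23\Big(\int f\,\nabla\cdot(|v|^\gamma\nabla\vp)\Big)\sigma(\dd t).
\end{equation}
To identify $\sigma$, choose such test functions $\vp_j$ with $0\le\vp_j\le|v|^2$, with $\vp_j=|v|^2$ for $1/j\le|v|\le j$, and with uniformly bounded second derivatives. By~\eqref{eq:radup} we can pass to the limit in~\eqref{eq:sigma} by dominated convergence. As $\int|v|^2f=E$ and $G[f,|v|^2]=0$,
\[
 0=-4n\Big(\int|w|^{2+\gamma}h(f)\Big)\dd t+\frac43(3+\gamma)\Big(\int|v|^\gamma f\Big)\sigma(\dd t).
\]
Thus $\sigma=3n\theta\,\dd t$, and~\eqref{eq:sigma} becomes~\eqref{eq:cond}.

\emph{Step 4: the bound on $n$.} For every level $\lambda'$ and every $\rho>0$ we have $U_{\lambda'}(t)\ge\int_{B_\rho}f_\ve(t)-2\lambda'|B_\rho|$. Hence $\liminf_\ve U_{\lambda'}(t)\ge n(t)$. Taking $\lambda'=2^j\lambda$ with $j$ large, we see that the lower limit of the left-hand side of~\eqref{eq:level} is at least $n(t)$. By Chebyshev's inequality, the right-hand side is at most $C\lambda^{5/2}\int_{t-\delta}^t\int\Gamma_\lambda(f_\ve)$. The function $\Gamma_\lambda$ is bounded and continuous, and $\Gamma_\lambda(r)\le(r-\lambda)_+$. Letting $\ve\to0$ gives \ref{S4}(b).
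\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Proposition~\ref{p:limit} gives \ref{S1}, \ref{S4}(a) and the assertion on bounded data. Lemma~\ref{l:ent}, with $t_\ve=\tau_\ve(s)$ and $\nu=g(s)$, gives \ref{S3} on $[0,\Ti)$. If $\Ti=\infty$, the proof is complete.

Otherwise let $\mu(\Ti)=\mi$ be the measure from Proposition~\ref{p:iso}. By upper semicontinuity the entropy inequalities extend to $t=\Ti$. In particular $S(\mi)\ge S(f_0)>0$. Proposition~\ref{p:radial}, applied to $\mu_0=\mi$ and shifted in time, defines $\mu$ on $[\Ti,\infty)$ and gives \ref{S2} and \ref{S4}(b). A second application of Lemma~\ref{l:ent} gives \ref{S3} on this interval. The inequalities of the two phases add up across $\Ti$, and $d$ is integrable because $S$ is bounded.
\end{proof}

\begin{remark}
The symmetry of $\mi$ is produced by the dynamics. After $\Ti$ we restart the approximation from $\mi$, and this preserves the symmetry. In the absence of a uniqueness theorem, we make no claim about other ways of continuing beyond $\Ti$.
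\end{remark}

\section{Finite-time condensation and relaxation to equilibrium}\label{sec:long}

Both $m_\alpha$ and $S(F_\alpha)$ are strictly decreasing in $\alpha$. Indeed, $\Phi'(F_\alpha)=|v|^2/(2\theta_\alpha)+\alpha$, and all $F_\alpha$ have energy $E$. Strict concavity therefore gives
\[
 S(F_{\alpha'})<S(F_\alpha)+\alpha(m_{\alpha'}-m_\alpha)\qquad\text{for }\alpha\ne\alpha' .
\]
Let $\alpha<\alpha'$. Adding the same inequality with $\alpha$ and $\alpha'$ exchanged, we get $m_{\alpha'}<m_\alpha$, and then $S(F_{\alpha'})<S(F_\alpha)$.

\begin{lemma}\label{l:comp}
Let $f_j$ be densities with mass at most $m$, momentum $0$ and energy $E$. Suppose that $\inf_jS(f_j)>0$, $\sup_j\cI(f_j)<\infty$ and $D(f_j)\to0$. Then a subsequence converges in $L^1$ to $F_\alpha$ for some $\alpha\ge0$.
\end{lemma}

\begin{proof}
Write $b_j=b(f_j)$. By~\eqref{eq:nondeg}, $\int b_j\ge c$. Choose $\xi_j$ with $\int|v-\xi_j|^2\jb v^\gamma h(f_j)\le C$; these points are then bounded. For every Borel set $B$,
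\begin{equation}\label{eq:ui2}
 \int_Bf_j\le\Big(\int|v-\xi_j|^2f_j^2\Big)^{1/2}\Big(\int_B|v-\xi_j|^{-2}\Big)^{1/2}\le C|B|^{1/6}.
\end{equation}
An inequality of this kind also underlies~\cite{Tos}. Since $b_j$ is bounded in $H^1$, a subsequence of $f_j$ converges a.e. By~\eqref{eq:ui2} it converges in $L^1$, to some $f\ne0$ with momentum $0$.

We claim that $f$ has energy $E$. For $\gamma>0$ this follows from the bound on $\int|v|^{2+\gamma}f_j$. For $\gamma=0$, let $\chi_R(v)=1-\chi(|v|/R)$ and $X=\chi_R(v)\,v\times w$. Since $z\times\nabla\chi_R=-w\times\nabla\chi_R$,
\[
 \cR\cdot X=-2\chi_R(|v|^2-|w|^2)+O\big(|w|^2\mathbf 1_{\{|v|>R\}}\big).
\]
We integrate by parts, using cut-off functions of $|v|^2+|w|^2$ and of $|z|$, which are annihilated by $\cR$. This gives
\[
 \Big|\iint b_j(v)b_j(w)\,\cR\cdot X\Big|\le CD(f_j)^{1/2}\Big(\iint b_j(v)b_j(w)|X|^2\Big)^{1/2}\le CD(f_j)^{1/2}.
\]
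Hence $\int_{|v|>2R}|v|^2b_j\le CR^{-2}+CD(f_j)^{1/2}$. As $f_j^2=b_jh(f_j)$, for large $R$ the Cauchy--Schwarz inequality yields $\int_{|v|>2R}|v|^2f_j\le C(\int_{|v|>2R}|v|^2b_j)^{1/2}$. The claim follows.

Finally, $D(f_j)\to0$ implies $\cR\sqrt{b(f)b(f_*)}=0$. The components of $\cR$ generate the rotations of $v-w$ at fixed $v+w$. So $b(f)b(f_*)$ depends only on $v+w$ and $|v-w|$. By Boltzmann's theorem (see~\cite{Vil}), a non-zero density of finite mass and energy with this property is a Maxwellian. Since $b(f)<1$, and since $f$ has momentum $0$ and energy $E$, we conclude that $f=F_\alpha$ with $\alpha\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
For $t\ne\Ti$ we have $\mu(t)=f(t)+n(t)\delta_0$, so $f(t)$ has momentum $0$ and energy $E$. Let $\mathcal T$ be a set of full measure, not containing $\Ti$, on which the almost everywhere statements in \ref{S3} hold. Along $\mathcal T$ the entropy increases to a limit $S_\infty$, and $\liminf_{t\to\infty}S(\mu(t))\ge S_\infty$.

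\emph{Step 1: a unique limit.} Since $d\in L^1(0,\infty)$, there are sequences $t_j\to\infty$ in $\mathcal T$ with $d(t_j)\to0$. Lemma~\ref{l:comp} applies to each of them, and every limit $F_\alpha$ satisfies $S(F_\alpha)=S_\infty$. This determines $\alpha$. Hence
\[
 f(t_j)\to F_\alpha\ \text{ in }L^1,\qquad n(t_j)\to m-m_\alpha\ge0
\]
for all such sequences. It follows that for each $\eta>0$ the set $\{t:\|f(t)-F_\alpha\|_{L^1}>\eta\}$ has finite measure. In particular,
\begin{equation}\label{eq:avg}
 \int_{t-1}^t\|f(t')-F_\alpha\|_{L^1}\,\dd t'\to0\qquad\text{as }t\to\infty .
\end{equation}

\emph{Step 2: identification of the limit.} Suppose that $m_\alpha<m$. Then $n(t_j)>0$ for large $j$, so $\Ti<\infty$. If $\alpha>0$, then $F_\alpha$ is bounded. In that case \ref{S4}(b), with $\delta=1$ and a large $\lambda>\sup F_\alpha$, and~\eqref{eq:avg} give $n(t)\to0$. This contradicts $n(t_j)\to m-m_\alpha$.

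So either $m_\alpha=m$, in which case $m\le m_c$, or else $\alpha=0$, $m>m_c$ and $\Ti<\infty$. In both cases $F_\alpha+(m-m_\alpha)\delta_0=\mu_\infty$.

\emph{Step 3: convergence along all times.} For $t\ne\Ti$,
\[
 \int\big[\Phi(F_\alpha)+\Phi'(F_\alpha)(f-F_\alpha)-\Phi(f)\big]=S_\infty-S(f(t))+\alpha\Big(\int f(t)-m_\alpha\Big).
\]
By Step 2 the last term is not positive, so the upper limit of the right-hand side is at most $0$. The integrand is non-negative and $\Phi$ is strictly concave. Hence $f(t)\to F_\alpha$ locally in measure. This implies the convergence of the entropy. As the energies are equal, Scheff\'e's lemma gives $\int|v|^2|f(t)-F_\alpha|\to0$. Together with the conservation of mass, this yields $\mu(t)\to\mu_\infty$ weakly.

If $m\le m_c$, then $\int f(t)\le\int F_\alpha$. Hence $f(t)\to F_\alpha$ in $L^1$ and $n(t)\to0$, which proves~(i). If $m>m_c$, let $\mathcal N=\{d>1\}\cup((0,\infty)\setminus\mathcal T)$, a set of finite measure. For $t\notin\mathcal N$ the quantity $\cI(f(t))$ is bounded, so the densities $f(t)$ are uniformly integrable by~\eqref{eq:ui2}. Thus $f(t)\to F_0$ in $L^1$ and $n(t)\to m-m_c$ along these times, which proves~(ii).
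\end{proof}

\appendix
\section{Appendix: existence for the approximate problem}

\begin{proof}[Proof of Proposition~\ref{p:approx}]
Fix $\ve$. For $N\ge1$ replace $|z|^\gamma$, in $a$, $\nabla V$ and $D_\ve$, by
\[
 k_N(z)=(|z|^2+N^{-2})^{\gamma/2}(1+|z|^2/N^2)^{-2},
\]
and add $N^{-1}\Delta f$ to the equation. We have $k_N\le\jb z^\gamma$ and $z\cdot\nabla k_N\le k_N$, and the new kernel $a_N$ is bounded together with all its derivatives.

\emph{Step 1: smooth solutions.} Freeze the coefficients $A$ and $\nabla V$ at a non-negative $g\in C([0,T];L^1)$ with the mass of $f_{0,\ve}$. They are then bounded, with all their $v$-derivatives, independently of $g$. The resulting equation is uniformly parabolic and semilinear, with a smooth, globally Lipschitz nonlinearity. It has a unique solution $f\ge0$, which has the same mass and is bounded in the Schwartz class on $[0,T]$, independently of $g$. For two inputs $g,\tilde g$, Kato's inequality gives $\|f(t)-\tilde f(t)\|_1\le C_{\ve,N,T}\int_0^t\|g-\tilde g\|_1$. Picard iteration therefore yields a global solution $f=f^N$, which is radial if $f_{0,\ve}$ is.

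This solution conserves mass and momentum, and its energy grows at a rate of at most $6m/N$. Let $D^N$ denote $D_\ve(f^N)$ computed with $k_N$. Symmetrising in $v$ and $w$ gives $\frac{\dd}{\dd t}S_\ve(f)\ge D^N$, and expanding the square gives
\begin{equation}\label{eq:JD}
 \int\frac{\nabla f\cdot A\nabla f}{h_\ve(f)}=D^N+\int f\Delta V\le D^N+8\iint\jb z^\gamma ff_* .
\end{equation}
Here we used $\Delta V=2(3k_N+z\cdot\nabla k_N)*f\le8\,k_N*f$.

\emph{Step 2: bounds independent of $N$.} In this step constants may depend on $\ve$, $p$ and $T$. Let $p\ge8$ and $M_p=\int\jb v^pf$. Formula~\eqref{eq:rad}, which holds with $k_N$ in place of $|z|^\gamma$, and the inequality $2(v-w)\cdot v\ge\jb v^2-\jb w^2$ give
\[
 |\Lambda_w\jb v^p|\le C\big(\jb v^p\jb w+\jb v^{p-2}\jb w^3\big),\qquad\nabla V\cdot v\ge\int k_N(z)\big(\jb v^2-\jb w^2\big)f_*\,\dd w\ge-CM_3 .
\]
Hence $M_p'\le C(M_p+M_3M_{p-2})\le CM_p$, by interpolation with $M_2$. So all moments are bounded on $[0,T]$.

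Next use~\eqref{eq:ren} with $\beta=r^2/2$ and $\vp=\jb v^p$. Since $h_\ve$ is convex, $0\le P_\beta\le B_\beta\le Cr^2$. The estimates above give $|\nabla\cdot(A\nabla\vp)|\le C\vp$ and $\nabla V\cdot\nabla\vp\ge p\,\vp\,(k_N*f-C)$. As $\Delta V\le8\,k_N*f$ and $p\ge8$, we obtain
\[
 \frac12\frac{\dd}{\dd t}\int\jb v^pf^2+\int\jb v^p\,\nabla f\cdot A\nabla f\le C\int\jb v^pf^2 .
\]
By~\eqref{eq:nondeg} and the first paragraph of the proof of Lemma~\ref{l:coer}, on each ball $A\ge cI$ for all large $N$, with $c$ independent of the ball.

\emph{Step 3: the limit $N\to\infty$.} By Step 2 and the Aubin--Lions lemma, along a subsequence $\jb v^pf^N\to\jb v^pf_\ve$ in $L^2((0,T)\times\R^3)$, and in $L^2(\R^3)$ for a.e.\ $t$, for all $p$ and $T$. At these times the coefficients converge locally uniformly in $v$. The limit solves the equation, conserves mass, momentum and energy, and satisfies $\jb v^pf_\ve\in L^2(0,T;H^1)$. The equation then gives $\partial_t(\jb v^pf_\ve)\in L^2(0,T;H^{-1})$, so $\jb v^pf_\ve$ is continuous with values in $L^2$.

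Put $d_\ve=\liminf_ND^N$. The entropy inequality follows from Fatou's lemma, first for almost all pairs of times and then, by continuity, for all. The bounds on $D_\ve$ and $J_\ve$ follow from~\eqref{eq:JD}, from $h_\ve\le h$, and from weak lower semicontinuity as in the proof of Lemma~\ref{l:ent}. The constant in the bound on $J_\ve$ depends only on the mass and the energy.
\end{proof}

\end{document}
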